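# A Bondal–Orlov theorem for spherical functors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective variety with ample or anti-ample canonical bundle. We classify the spherical functors from $D^b(X)$ to a smooth and proper dg category generated by the image. They come from divisors in $X$, double covers of $X$, and conic bundles having $X$ as a bisection. Up to crepant categorical resolution, the same three families give all spherical functors from $D^b(X)$ to a variety of dimension at most $\dim X$. As a consequence, we list all spherical functors between two varieties with ample or anti-ample canonical bundles.

## 1. Introduction

Let $F\colon\mathcal A\to\mathcal B$ be a functor with left adjoint $L$ and right adjoint $R$. Its cotwist $C$ and twist $T$ are defined by the triangles
$$C\to \mathrm{id}\to RF\qquad\text{and}\qquad FR\to\mathrm{id}\xrightarrow{\ \theta\ }T .$$
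Following Hochenegger and Meachan [HM], we call $F$ *spherelike* if $C$ is an autoequivalence, and *spherical* if moreover $R\cong CL[1]$. We call $F$ *dominant* if its image classically generates $\mathcal B$.

Segal [Seg] showed that every autoequivalence is the twist of a spherical functor, so no general classification can be expected. Hochenegger and Meachan asked whether the cotwist must have a specific shape when the categories are of geometric origin. For equivalences, the model for such a statement is the theorem of Bondal and Orlov [BO]: if $\omega_X$ is ample or anti-ample, then all autoequivalences of $D^b(X)$ are composed of automorphisms, line bundles and shifts. We prove its counterpart for spherical functors.

The answer involves three kinds of *elementary* functors out of $D^b(X)$, defined precisely in Section 3.1:

- (I) restriction to a nonzero effective divisor $Z\subset X$;
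- (II) pullback to a reduced double cover $Z\to X$;
- (III) induction to the even Clifford algebra of a conic bundle $Z\to S$ having $X$ as a bisection, where $S$ is the orbifold quotient of $X$ by an involution.

An elementary functor is *smooth* if $Z$ is smooth.

**Theorem A.** *Let $X$ have ample or anti-ample canonical bundle, and let $\mathcal B\neq0$ be a smooth and proper dg category. A functor $F\colon D^b(X)\to\mathcal B$ is spherelike and dominant if and only if it is a smooth elementary functor followed by an equivalence. All such functors are spherical.*

This is proven in Section 4. For geometric codomains we can drop dominance. As in the theorem of Bondal and Orlov, only one of the two varieties needs a positivity assumption.

**Theorem B.** *Let $X$ have ample or anti-ample canonical bundle, and let $Y$ be any smooth projective variety with $\dim Y\le\dim X$. A nonzero functor $F\colon D^b(X)\to D^b(Y)$ is spherical if and only if it is an elementary functor followed by a fully faithful functor whose image is preserved by the Serre functor of $Y$.*

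*In this case $\dim Y=\dim X-1$ in type (I), and $\dim Y=\dim X$ in types (II) and (III). The second functor is an equivalence if and only if the elementary functor is smooth.*

Compatibility with the Serre functor is the condition defining weakly crepant categorical resolutions [K2]. Theorem B therefore says that $D^b(Y)$ is such a resolution of the codomain of an elementary functor.

**Theorem C.** *Suppose that each of $X$ and $Y$ has ample or anti-ample canonical bundle. The nonzero spherical functors $D^b(X)\to D^b(Y)$ are exactly*
$$\mathcal N\otimes g^*(-)[m]\quad (g\colon Y\to X)\qquad\text{and}\qquad g_*(\mathcal N\otimes-)[m]\quad(g\colon X\to Y),$$
*where $g$ is a divisorial embedding or a double cover, $\mathcal N$ is a line bundle, and $m\in\mathbb Z$.*

These two theorems are proven in Section 5. There we also show, with no assumption on canonical bundles, that the twist and cotwist of a spherical functor between varieties have eigenvalues $\pm1$ on K-theory. So Segal's theorem fails if the source is required to be a variety.

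The proofs study the monad $RF$ at the generic point of $X$. There it is either zero or a two-dimensional extension of the function field. The main work is to exclude nilpotent extensions. For Theorem A we use the smoothness of $\mathcal B$, and for Theorem B we use Serre duality on $Y$.

That types (I) and (II) are spherical is well known [Add], and they underlie Kuznetsov's examples of fractional Calabi–Yau categories [K3]. Spherical functors were studied through their monads by Segal [Seg] and Christ [Chr], and the monads in question are noncommutative divisors in the sense of Seidel [Sei]. The algebras of type (III) include Chan's noncommutative double covers [Cha]. Our computation at the generic point is a special case of Cohn's analysis of quadratic extensions [Coh]. The conic bundle is recovered from the commutator as in [K4]; see also [CI]. Brav, Gao and Wang [BGW] use the vanishing of traces of nilpotent and negative-degree endomorphisms to constrain smooth and proper Calabi–Yau categories. Section 5.2 uses the same mechanism in a twisted and relative form, which we prove directly.

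### Conventions

We work over an algebraically closed field $k$ of characteristic zero. The varieties $X$ and $Y$ are always smooth, projective and connected. Categories are idempotent complete and dg enhanced. Functors are dg functors and are identified with their kernels, and the same applies to morphisms of functors. Smooth and proper categories are called *saturated*. They have Serre functors $\mathbb S$, and functors between them have both adjoints.

We write $\widehat{\mathcal B}$ for the derived category of all dg modules over $\mathcal B$, so that $\widehat{D^b(X)}=D_{qc}(X)$. Functors and adjunctions extend to these categories and commute with colimits. The thick closure of the image of $F$ is denoted by $\langle F\rangle$.

## 2. Preliminaries

### 2.1. Spherelike functors

For any $F$ we have
$$TF\cong FC[2]\qquad\text{and}\qquad RT\cong CR[2].\tag{2.1}$$
If $F$ is spherical, then $T$ is an autoequivalence and both adjoints are spherical. The cotwist of $L$ is $T^{-1}$ [AL]. A functor $F$ is dominant if and only if $R$ kills no nonzero object of $\widehat{\mathcal B}$.

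Let $F$ be a spherelike functor between saturated categories, and let $Q$ be the cocone of the canonical map $R\to CL[1]$. By [HM, §§4.2–4.3], we have $QF=0$, and $Q=0$ if and only if $F$ is spherical. Moreover, there is a triangle
$$F\,\mathbb S_{\mathcal A}C^{-1}[-1]\to\mathbb S_{\mathcal B}F\to Q^r\mathbb S_{\mathcal A},$$
where $Q^r$ is the right adjoint of $Q$.

**Lemma 2.1.** *Such a functor $F$ is spherical if and only if $\mathbb S_{\mathcal B}$ preserves $\langle F\rangle$. In that case $FC\cong\mathbb S_{\mathcal B}^{-1}F\,\mathbb S_{\mathcal A}[-1]$. In particular, dominant spherelike functors are spherical.*

*Proof.* If $Q=0$, the triangle gives both the formula and the invariance of $\langle F\rangle$. Conversely, suppose that $\langle F\rangle$ is invariant. Then every object $Q^r\mathbb S_{\mathcal A}A$ lies in $\langle F\rangle$. It also lies in $\langle F\rangle^\perp$, because $QF=0$. Hence $Q^r=0$, and so $Q=0$. ∎

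### 2.2. Monads

For $F\colon D^b(X)\to\mathcal B$, the monad $M=RF$ is an algebra in $D_{qc}(X\times X)$ under convolution.

**Lemma 2.2.** *The corestriction $D^b(X)\to\langle F\rangle$ is determined up to equivalence by the algebra $M$. If $M$ is a sheaf whose support is finite over both factors, then this algebra is determined by its unit and the product $\mathcal H^0(M\circ M)\to M$.*

*Proof.* On the localising subcategory generated by the image of $F$, the functor $R$ is conservative and preserves colimits. The Barr–Beck–Lurie theorem [Lur, Thm. 4.7.3.5] identifies this subcategory with $M$-modules, and $F$ with the free module functor. Its compact objects form $\langle F\rangle$.

In the second situation, all convolution powers of $M$ lie in non-positive degrees. Their mapping spaces to $M$ are therefore discrete, so an algebra structure carries no higher coherence data. ∎

### 2.3. Standard autoequivalences

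An autoequivalence of $D^b(X)$ is *standard* if it has the form $\Gamma[e]$, where the kernel of $\Gamma$ is a line bundle on the graph of an automorphism $\sigma$. We use the following results of [BO], valid when $\omega_X$ is ample or anti-ample.

1. Every autoequivalence of $D^b(X)$ is standard.
2. If $D^b(Y)\simeq D^b(X)$, then $Y\cong X$.
3. If $P\otimes\omega_X\cong P$, $\operatorname{Hom}(P,P)=k$ and $\operatorname{Ext}^{<0}(P,P)=0$, then $P$ is a shift of the skyscraper sheaf of a closed point.

## 3. Elementary functors

### 3.1. Definition and first properties

Let $\sigma\ne\mathrm{id}$ be an involution of $X$. Its fixed locus is a disjoint union $X_1\sqcup X_2$, where $X_1$ is a smooth divisor and $X_2$ has codimension at least two. Glue the smooth variety $S^\circ=(X\setminus X_2)/\sigma$ to the stack $[(X\setminus X_1)/\sigma]$ along the free locus. The result is a smooth proper Deligne–Mumford stack $S$ with coarse space $X/\sigma$. The quotient map $\rho\colon X\to S$ is finite and flat of degree two.

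A *conic bundle with bisection $X$* consists of:

- a rank three bundle $V$ on $S$, with a generically nondegenerate quadratic form $q$ taking values in a line bundle;
- a rank two subbundle $W\subset V$, with an isomorphism $\mathcal Cl_0(W,q)\cong\rho_*\mathcal O_X$ of algebras.

The discriminant of $q|_W$ defines the branch divisor of $\rho$, which is smooth. So $q|_W$ vanishes nowhere. Consequently $Z=\{q=0\}\subset\mathbb P(V)$ is flat over $S$, and $Z\cap\mathbb P(W)\cong X$. The even Clifford algebra $\Lambda=\mathcal Cl_0(V,q)$ contains $\rho_*\mathcal O_X$.

**Definition 3.1.** The *elementary functors* are:

- (I) $g^*\colon D^b(X)\to\operatorname{Perf}(Z)$, where $g\colon Z\hookrightarrow X$ is a nonzero effective divisor;
- (II) $g^*\colon D^b(X)\to\operatorname{Perf}(Z)$, where $g\colon Z\to X$ is finite and flat of degree two and $Z$ is reduced, possibly disconnected;
- (III) $-\otimes_{\mathcal O_X}\Lambda\colon D^b(X)\to\operatorname{Perf}(S,\Lambda)$, for a conic bundle $Z\to S$ with bisection $X$.

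**Lemma 3.2.** *An elementary functor is dominant and has standard cotwist $\Gamma[e]$. In type (I) we have $e=0$. In types (II) and (III) we have $e=-1$, and the automorphism underlying $\Gamma$ is the identity and the involution $\sigma$, respectively. The codomain is saturated if and only if $Z$ is smooth.*

*Proof.* The right adjoints are forgetful functors, which gives dominance. The cotwists are given by tensoring with $\mathcal O(-Z)$, with $(g_*\mathcal O_Z/\mathcal O_X)[-1]$ and with $(\Lambda/\rho_*\mathcal O_X)[-1]$.

In type (III), choose locally a vector $w\in W$ with $q(w)$ invertible. Complete it to a basis $w,w',w''$ of $V$ with $w'\in W$ and $w',w''\perp w$. Put $t=ww'$ and $v=ww''$. Then $1,t$ is a basis of $\rho_*\mathcal O_X$, the elements $1,t,v,tv$ form a basis of $\Lambda$, and $tv+vt$ is a scalar. So $\Lambda/\rho_*\mathcal O_X$ is a line bundle on $X$ whose left and right actions differ by $\sigma$.

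If $\mathcal B$ is saturated, an object of $\widehat{\mathcal B}$ is compact as soon as $\operatorname{Hom}^*(A,-)$ is finite dimensional on it for every compact $A$. So if the codomain is saturated, then all coherent sheaves on $Z$, respectively all coherent $\Lambda$-modules, are perfect. In types (I) and (II) this means that $Z$ is smooth, and the converse is standard.

In type (III) we use Kuznetsov's semiorthogonal decomposition
$$D^b(Z)=\langle D^b(S,\Lambda),\,D^b(S)\rangle$$
and its restriction to perfect complexes [K1, Thm. 4.2]. It holds over the stack $S$ by descent [BS]. If all coherent $\Lambda$-modules are perfect, then so are all coherent sheaves on $Z$, and $Z$ is smooth. If $Z$ is smooth, then $D^b(Z)$ is saturated [BLS], and so is its component $\operatorname{Perf}(S,\Lambda)$. ∎

### 3.2. The generic point

For the rest of Section 3, let $F\colon D^b(X)\to\mathcal B$ be a nonzero functor with standard cotwist $C=\Gamma[e]$. Its monad fits into the triangle
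$$\mathrm{id}\to M\to\Gamma[e+1].\tag{3.1}$$

Let $K$ be the function field of $X$, viewed also as a constant sheaf. Complexes of $K$-vector spaces form a full subcategory of $D_{qc}(X)$, closed under cones and colimits. It is preserved by $\Gamma$, and hence by $M$. Consider the graded ring
$$E=\operatorname{Hom}^*(FK,FK)=H^*(MK).$$
The map $CK\cong K[e]\to K$ is either invertible or zero. In the first case $E=0$. In the second case there is an exact sequence of graded $K$-bimodules
$$0\to K\to E\to\Gamma K[e+1]\to0,$$
so $E$ has dimension two over $K$ on either side.

**Definition 3.3.** We call $F$ *degenerate* if $E\ne0$ and either $e\neq-1$ or $E$ is not semisimple.

**Lemma 3.4.** *If $F$ is degenerate, then $E=K\oplus J$, where $J=\xi K$ is a two-sided ideal concentrated in degree $d=-e-1$ and $J^2=0$. If $d=0$, then $J$ is the set of non-units of $E$.*

*Proof.* If $d\ne0$, take the part of degree $d$. Its square lies in degree $2d\notin\{0,d\}$, so it vanishes. If $d=0$, take the radical of the Artinian ring $E$. It is nonzero, nilpotent and meets $K$ trivially. So it is one-dimensional and squares to zero. ∎

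### 3.3. Recognising elementary functors

**Proposition 3.5.** *If $F$ is not degenerate, then $D^b(X)\to\langle F\rangle$ is an elementary functor followed by an equivalence.*

*Proof.* By Lemma 2.2 it suffices to identify $M$ with the monad of an elementary functor.

Suppose first that $E=0$. Then $e=0$, and the map of kernels $\Gamma\to\mathcal O_\Delta$ is generically invertible. So $\sigma=\mathrm{id}$ and $M=\mathcal O_Z$ for an effective divisor $Z$ in the diagonal. It is nonzero because $F\neq0$. The unit $\mathcal O_\Delta\to M$ is surjective and therefore determines the product. This is type (I).

Now let $e=-1$ and let $E\neq0$ be semisimple. By (3.1), $M$ is a sheaf which is locally free of rank two over each factor. It embeds in its generic stalk, which is the ring $E$. Choose $\xi\in E\setminus K$. After replacing $\sigma$ by its inverse if necessary, we have $\xi f-\sigma(f)\xi\in K$ for all $f\in K$.

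*The case $\sigma=\mathrm{id}$.* Put $\delta(f)=[\xi,f]\in K$, and write $\xi^2=a\xi+b$ with $a,b\in K$. Taking the commutator with $f$ gives
$$2\delta(f)\xi+\delta^2(f)=a\,\delta(f).$$
Hence $\delta=0$, and $E$ is commutative and reduced. So $M$ is a reduced commutative $\mathcal O_X$-algebra, locally free of rank two. This is type (II).

*The case $\sigma\ne\mathrm{id}$.* As a module over the commutative ring $K\otimes_kK$, the ring $E$ is an extension of two non-isomorphic simple modules. The extension splits, so we may assume that $\xi f=\sigma(f)\xi$. Semisimplicity gives $\xi^2\ne0$. Since $\xi^2f=\sigma^2(f)\xi^2$ and $\sigma^2\neq\sigma$, we get $\xi^2\in K$ and $\sigma^2=\mathrm{id}$. Also $\xi^2$ commutes with $\xi$, so it lies in $K^\sigma$. Thus $E$ is a quaternion algebra over $K^\sigma$, whose conjugation restricts to $\sigma$ on $K$.

Since $K^\sigma$ is central in $E$, the sheaf $M$ defines a sheaf of algebras on $S^\circ$ containing $\rho_*\mathcal O_X$. Let $\Lambda$ be its direct image on $S$. The complement of $S^\circ$ has codimension at least two. So by Hartogs' theorem, the left $\mathcal O_X$-module $\Lambda$ is the rank two bundle underlying $M$. In particular, $\Lambda/\rho_*\mathcal O_X$ is a line bundle on $X$, with right action twisted by $\sigma$. The monad of $-\otimes_{\mathcal O_X}\Lambda$ and $M$ are both locally free over $X$, and they agree as algebras away from $X_2$. Hence they are isomorphic.

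It remains to write $\Lambda$ as a Clifford algebra. The reduced trace is half the trace of the regular representation, so it maps $\Lambda$ to $\mathcal O_S$. Étale locally on $S$, choose elements $t,v$ of reduced trace zero such that $1,t$ is a basis of $\rho_*\mathcal O_X$ and $1,v$ is a left $\mathcal O_X$-basis of $\Lambda$. Then
$$t^2=s,\qquad v^2=r,\qquad tv+vt=2u$$
for some $s,r,u\in\mathcal O_S$, and $1,t,v,tv$ is a basis of $\Lambda$. Modulo scalars,
$$\tfrac12[v,tv]=-rt+uv,\qquad\tfrac12[tv,t]=ut-sv,\qquad\tfrac12[t,v]=tv.$$

Put $V=(\Lambda/\mathcal O_S)^\vee$ and $W=(\Lambda/\rho_*\mathcal O_X)^\vee$. Half the commutator is a map $\bigwedge^2V^\vee\to V^\vee$, that is, a bilinear form $q$ on $V$ with values in $\det V$. In the basis $z_1,z_2,z_3$ dual to $t,v,tv$, its matrix is
$$\begin{pmatrix}-r&u&0\\u&-s&0\\0&0&1\end{pmatrix},$$
and $W$ is spanned by $z_2,z_3$. So $q$ is symmetric. It is generically nondegenerate because $E$ is a quaternion algebra.

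The reduced trace gives a splitting $\Lambda=\mathcal O_S\oplus V^\vee$, and antisymmetrisation gives
$$\mathcal Cl_0(V,q)=\mathcal O_S\oplus\bigl(\textstyle\bigwedge^2V\otimes\det V^{-1}\bigr)=\mathcal O_S\oplus V^\vee .$$
The global isomorphism of bundles $(\mathrm{id},-\mathrm{id})$ is locally given by
$$t\mapsto z_3z_2,\qquad v\mapsto z_1z_3,\qquad tv\mapsto z_2z_1 .$$
We have $(z_3z_2)^2=s$ and $(z_1z_3)^2=r$. The two products of $z_3z_2$ and $z_1z_3$ are $z_2z_1$ and $z_1z_2$, whose sum is $2u$. So this is an isomorphism of algebras, and it sends $\rho_*\mathcal O_X$ to $\mathcal Cl_0(W,q)$. This is type (III). ∎

## 4. Saturated codomains

In this section $\mathcal B$ is saturated. In Section 4.1, $F\colon D^b(X)\to\mathcal B$ is a functor with standard cotwist $\Gamma[e]$.

### 4.1. Dominant functors are not degenerate

Write $\theta^N\colon\mathrm{id}\to T^N$ for the composite of the maps $\theta T^j\colon T^j\to T^{j+1}$ with $0\le j<N$.

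**Lemma 4.1.** *If $F$ is dominant, then $\theta^N=0$ for some $N$.*

*Proof.* The map $RFR\to R$ is split surjective, so $R\theta=0$. Hence $R$ kills $\operatorname{hocolim}T^j$, and by dominance this colimit is zero. Since $\mathcal B$ is smooth, the identity is a compact bimodule. So it maps to zero at a finite stage. ∎

The next construction is modelled on that of simple modules over positive dg algebras [KN].

**Lemma 4.2.** *If $F$ is degenerate, there is an object $B\in\widehat{\mathcal B}$ with $RB\cong K$.*

*Proof.* Let $\xi$ and $d$ be as in Lemma 3.4. Suppose that $A\in\widehat{\mathcal B}$ is such that $RA$ is a complex of $K$-vector spaces. Then
$$h(A)=\operatorname{Hom}^*(FK,A)=H^*(RA)$$
is a graded right $E$-module.

We construct such objects $A_1\to A_2\to\cdots$ with $h(A_j)=aK\oplus b_jK$, where
$$\deg a=0,\qquad \deg b_j=d_j:=j(d-1)+1,\qquad b_j\xi=0 .$$
The transition maps will preserve $a$ and kill $b_j$. Start with $A_1=FK$, $a=1$ and $b_1=\xi$.

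Let $A_{j+1}$ be the cone of $b_j\colon FK[-d_j]\to A_j$. On $h$, this morphism is the map $E\to h(A_j)$, $y\mapsto b_jy$. Its image is $b_jK$ and its kernel is $\xi K$. We obtain an exact sequence of $E$-modules
$$0\to aK\to h(A_{j+1})\to\xi K[1-d_j]\to0 .$$
Let $b_{j+1}$ be a homogeneous lift of $\xi$. It has degree $d_j+d-1=d_{j+1}$. The element $b_{j+1}\xi$ lies in $aK$, since $\xi^2=0$. Its degree is $(j+2)(d-1)+2$, which is nonzero because $j+2\geq3$. So $b_{j+1}\xi=0$, and the induction continues.

As $R$ commutes with colimits, $B=\operatorname{hocolim}A_j$ satisfies $H^*(RB)=aK$. ∎

**Proposition 4.3.** *If $F$ is dominant, then it is not degenerate.*

*Proof.* Suppose that it is degenerate. Take $B$ as in Lemma 4.2 and put $B_j=T^jB$. By (2.1),
$$RB_j\cong K[j(e+2)].$$
In particular $B_j\neq0$. By Lemma 4.1, the map $B_0\to B_N$ vanishes for some $N$. Let $i<N$ be maximal such that $B_i\to B_N$ vanishes.

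Consider the triangle $FRB_i\to B_i\to B_{i+1}$. It shows that the nonzero map $B_{i+1}\to B_N$ factors through $FRB_i[1]$. Therefore
$$0\ne\operatorname{Hom}(FRB_i[1],B_N)=\operatorname{Hom}\bigl(K,K[(N-i)(e+2)-1]\bigr).$$
This forces $(N-i)(e+2)=1$, so $e=-1$ and $N=i+1$.

Thus $B_i\to B_{i+1}$ vanishes, and $B_i$ is a direct summand of $FRB_i\cong FK[i]$. The ring $E$ is local by Lemma 3.4, so $FK$ is indecomposable and $B_i\cong FK[i]$. But $RB_i$ has dimension one over $K$, whereas $RFK$ has dimension two. ∎

### 4.2. The classification

*Proof of Theorem A.* A smooth elementary functor is dominant and spherelike by Lemma 3.2, and so it is spherical by Lemma 2.1.

Conversely, let $F$ be dominant and spherelike. Its cotwist is standard by [BO]. By Propositions 4.3 and 3.5, $F$ is an elementary functor followed by an equivalence. This functor is smooth by Lemma 3.2. ∎

Recall from [HM] that a functor is *exceptional* if it is fully faithful and has both adjoints.

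**Corollary 4.4.** *Let $\omega_X$ be ample or anti-ample, and let $F\colon D^b(X)\to\mathcal B$ be a nonzero spherelike functor. Then $\langle F\rangle$ is admissible if and only if $F$ is a smooth elementary functor followed by an exceptional functor.*

*Proof.* An admissible subcategory of $\mathcal B$ is saturated, and corestriction to $\langle F\rangle$ does not change the cotwist. So Theorem A applies. The converse is clear. ∎

**Remark 4.5.** The assumption on $\omega_X$ was used only to see that $C$ is standard. Theorem A therefore classifies dominant functors with standard cotwist on any $X$. The same remark applies to Theorem B.

## 5. Geometric codomains

In Sections 5.1 and 5.2, $F\colon D^b(X)\to D^b(Y)$ is a nonzero spherical functor with kernel $\mathcal P$. Throughout, we put
$$n=\dim X,\qquad c=\dim Y-\dim X,\qquad\mathcal L=\omega_X\boxtimes\omega_Y^{-1}.$$

### 5.1. The shape of the cotwist

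**Proposition 5.1.**

1. *The kernel of $FC^j$ is $\mathcal P\otimes\mathcal L^j[-j(c+1)]$.*
2. *If $C=\Gamma[e]$ is standard, then $e=-c-1$ and $F\Gamma$ has kernel $\mathcal P\otimes\mathcal L$. If $T$ is standard, then its shift is $1-c$.*
3. *Put $\epsilon=(-1)^{c+1}$ and $N=\dim X+\dim Y+1$. In the Grothendieck rings of kernels,*
$$(C-1)(C-\epsilon)^N=0\qquad\text{and}\qquad(T-\epsilon)^N(T-1)=0.$$

*Proof.* Part (1) follows by iterating the formula in Lemma 2.1, since $\mathbb S_X$ commutes with $C$.

Composing with $\Gamma$, or tensoring with $\mathcal L$, does not change the degrees in which $\mathcal P$ has cohomology. Comparing these degrees in (1) and (2.1) gives (2).

For (3), note that $([\mathcal L]-1)^N=0$ in $\mathrm K_0(X\times Y)$. So (1) and (2.1) give $F(C-\epsilon)^N=0=(T-\epsilon)^NF$. Now compose with $R$, and use $1-C=RF$ and $1-T=FR$. ∎

**Example 5.2.** The Fourier transform of an elliptic curve acts on rank and degree with eigenvalues $\pm\sqrt{-1}$. So it is neither the twist nor the cotwist of a spherical functor between derived categories of smooth projective varieties.

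### 5.2. Traces

For a kernel $\mathcal G$ and a closed point $x$, write $\mathcal G_x=\Phi_{\mathcal G}(\mathcal O_x)$. Serre duality on $Y$ says that composition followed by the trace is a perfect pairing
$$\operatorname{Hom}(\mathcal G_x,\mathcal G_x\otimes\omega_Y[c])\times\operatorname{Ext}^n(\mathcal G_x,\mathcal G_x)\to H^{\dim Y}(Y,\omega_Y)=k .\tag{5.1}$$

**Lemma 5.3.** *Assume that $c\le0$. Let $U\subset X$ be open, let $\mathcal G\in D^b(U\times Y)$, and let $\zeta\colon\mathcal G\to\mathcal G\otimes\omega_Y[c]$. If $c=0$, assume that $(\zeta\otimes\omega_Y)\circ\zeta$ is zero on cohomology sheaves. Then $\zeta_x$ pairs to zero with $\Phi_{\mathcal G}(\alpha)$ for all $x\in U$ and all $\alpha\in\operatorname{Ext}^n(\mathcal O_x,\mathcal O_x)$.*

*Proof.* Fix $x$ and $\alpha$, and denote the pairing by $\operatorname{tr}(\mathcal G,\zeta)$. The morphism $\Phi_{\mathcal G}(\alpha)$ is natural in $\mathcal G$ at the level of enhancements. Traces of filtered morphisms are additive [Ill, V.3.7]. Hence $\operatorname{tr}(\mathcal G,\zeta)$ is additive along any finite filtration of $\mathcal G$ to which $\zeta$ lifts.

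Since $c\le0$, the morphism $\zeta$ lifts to the filtration by canonical truncations. We may therefore assume that $\mathcal G$ is a sheaf. If $c<0$, then $\zeta=0$. If $c=0$, then $\zeta$ maps $\mathcal G$ into $\ker\zeta\otimes\omega_Y$. So it respects the filtration $\ker\zeta\subset\mathcal G$ and is zero on both graded pieces. ∎

**Proposition 5.4.** *If $C=\Gamma[e]$ is standard and $c\le0$, then $F$ is not degenerate.*

*Proof.* Suppose that it is degenerate. By Proposition 5.1, the ideal $J$ of Lemma 3.4 lies in degree $d=c$.

We first observe that the triangle of kernels (3.1) splits over a dense open subset $U$ of the source. If $c=0$, the sub-bimodule $J\subset E$ is a splitting at the generic point, and it spreads out. If $c<0$, the connecting map $\Gamma[e]\to\mathrm{id}$ is zero. This holds for degree reasons when $e>0$, and because $E\neq0$ when $e=0$.

By adjunction, the splitting $\Gamma\to M[c]$ corresponds to a morphism $\xi\colon F\Gamma\to F[c]$ of functors on $D_{qc}(U)$. Shrink $U$ so that $\omega_X$ and the line bundle defining $\Gamma$ are trivial on it. By Proposition 5.1(2), $\xi$ becomes a morphism
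$$\zeta\colon\mathcal P\to\mathcal P\otimes\omega_Y[c]$$
on $U\times Y$. For each $x\in U$ we have $\zeta_x\ne0$, because $\xi_x$ is adjoint to a split monomorphism.

Suppose that $c=0$. We have $FK\otimes\omega_Y^{-1}\cong F\Gamma K\cong FK$. So on $K$, both $\zeta$ and $\zeta\otimes\omega_Y$ give non-invertible morphisms between objects isomorphic to $FK$. Their composite vanishes, since the non-units of $E$ form the square-zero ideal $J$. The cohomology sheaves of $FK$ are the generic fibres of those of $\mathcal P$. So after shrinking $U$, the morphism $\zeta$ satisfies the hypothesis of Lemma 5.3.

For any $c\le 0$, the splitting gives
$$\operatorname{Ext}^n(\mathcal P_x,\mathcal P_x)=\operatorname{Ext}^n(\mathcal O_x,\mathcal O_x)\oplus\operatorname{Ext}^{n-c}(\mathcal O_x,\Gamma\mathcal O_x).$$
The first summand consists of the morphisms $F\alpha$. It pairs to zero with $\zeta_x$ by Lemma 5.3. The second summand vanishes if $c<0$. It also vanishes if $\sigma\neq\mathrm{id}$ and $x$ is not a fixed point.

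In the remaining case, $c=0$ and $\Gamma$ is the identity over $U$. Then $\xi$ is an endomorphism of $\mathcal P$ on $U\times Y$, and the second summand consists of the morphisms $\xi_x\circ F\alpha$. As above, $\zeta\circ\xi$ is zero on cohomology sheaves after shrinking $U$. Lemma 5.3, applied to $\zeta\circ\xi$, shows that the second summand also pairs to zero with $\zeta_x$.

So in every case, for general $x$, the nonzero morphism $\zeta_x$ lies in the kernel of the perfect pairing (5.1). This is a contradiction. ∎

*Proof of Theorem B.* Let $F$ be spherical. Its cotwist is standard by [BO]. By Propositions 5.4 and 3.5, $F$ is an elementary functor followed by a fully faithful functor with image $\langle F\rangle$. This image is preserved by $\mathbb S_Y$ by Lemma 2.1.

Conversely, such a composite has the same monad as the elementary functor. So it is spherelike, and it is spherical by Lemma 2.1. The dimension of $Y$ follows from $e=-c-1$ and Lemma 3.2.

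If the second functor is an equivalence, then $Z$ is smooth by Lemma 3.2. If $Z$ is smooth, then $\langle F\rangle$ is saturated and hence admissible. Being invariant under $\mathbb S_Y$, it is an orthogonal direct summand of $D^b(Y)$. As $Y$ is connected, it is all of $D^b(Y)$. ∎

### 5.3. When both canonical bundles are ample or anti-ample

*Proof of Theorem C.* The listed functors are spherical, since up to equivalences they are smooth elementary functors or their adjoints. The list is closed under taking adjoints. So for the converse we may assume that $c\le0$.

By [BO] and Proposition 5.1, we have $T=\Gamma'[1-c]$ with $\Gamma'$ a line bundle on a graph. Since $1-c>0$, the class
$$\theta^N\in\operatorname{Ext}_{Y\times Y}^{N(1-c)}(\mathcal O_\Delta,\Gamma'^N)$$
vanishes for large $N$. If $B\in D_{qc}(Y)$ satisfies $RB=0$, then $RT^jB=0$ for all $j$ by (2.1). So $\theta^N$ is invertible on $B$, and $B=0$. Hence $F$ is dominant, and Theorem A applies.

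In types (I) and (II), we have $F=\Phi\circ g^*$ for an equivalence $\Phi\colon D^b(Z)\to D^b(Y)$. Then $Z$ is connected. By [BO], $Z\cong Y$ and $\Phi$ is standard. So $F$ is of the first kind in the list.

In type (III) we have $c=0$. For general $x$, the algebra $\Lambda$ is Azumaya at $\rho(x)$. Both $F\mathcal O_x$ and $F\mathcal O_{\sigma x}$ then correspond to its unique simple module at that point. By Proposition 5.1(2),
$$F\mathcal O_x\otimes\omega_Y^{-1}\cong F\mathcal O_{\sigma x}\cong F\mathcal O_x.$$
So $F\mathcal O_x\cong\mathcal O_y[m]$ for some $y$ and $m$, by the description of point objects in Section 2.3. It follows that
$$R\mathcal O_y\cong(\mathcal O_x\oplus\mathcal O_{\sigma x})[-m]\qquad\text{and}\qquad FR\mathcal O_y\cong\mathcal O_y^{\oplus2}.$$
Therefore $T\mathcal O_y$ is supported at $y$.

Over a dense open subset of $X$, the support of $\mathcal P$ consists of these pairs $(x,y)$. It has dimension $n$ and finite fibres over $Y$, so the points $y$ are dense in $Y$. Hence the automorphism underlying $T$ is the identity.

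Since $c=0$, the argument above shows that $L$ is dominant too. Its cotwist is $T^{-1}$, so $L$ is of type (II) by Theorem A and Lemma 3.2. Thus $L$ is of the first kind in the list, and $F$ is of the second. ∎

### 5.4. Examples

**Example 5.5.** Take a smooth cubic threefold and a line on it with trivial normal bundle. The blowup $Z$ of the line is a conic bundle over $\mathbb P^2$. The exceptional divisor $X\cong\mathbb P^1\times\mathbb P^1$ is a relative hyperplane section, and it is a double cover of $\mathbb P^2$. We obtain a spherical functor of type (III),
$$D^b(\mathbb P^1\times\mathbb P^1)\to D^b(\mathbb P^2,\Lambda).$$
Its codomain contains the Kuznetsov component of the cubic [BMMS].

**Example 5.6.** For any involution, the pushforward $\rho_*\colon D^b(X)\to D^b(S)$ is of type (III), with $\Lambda=\mathcal End(\rho_*\mathcal O_X)$. Let $X=\mathbb P^1\times\mathbb P^1$, with an involution having exactly four fixed points. The McKay correspondence identifies $D^b(S)$ with $D^b(Y)$, where $Y$ is the minimal resolution of $X/\sigma$. The resulting spherical functor is not in the list of Theorem C, although $\omega_Y^{-1}$ is nef and big. So type (III) is needed in Theorem B.

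**Example 5.7.** Let $Z\subset\mathbb P^3$ be a singular surface with only Du Val singularities, and let $Y\to Z$ be its minimal resolution. Pullback $\operatorname{Perf}(Z)\to D^b(Y)$ is fully faithful, and its image is preserved by the Serre functor. So $D^b(\mathbb P^3)\to D^b(Y)$ is spherical but not dominant.

The restriction on dimensions in Theorem B cannot be dropped. For instance, a spherical object on a variety of positive dimension defines a degenerate spherical functor from the derived category of a point. When $\dim Y>\dim X$, Proposition 5.1 still determines the shift of a standard cotwist and constrains its automorphism, but the following remains open.

**Question 5.8.** If a nonzero spherical functor $D^b(X)\to D^b(Y)$ has standard cotwist with underlying automorphism $\sigma$, must $\sigma^2=\mathrm{id}$? By Theorem B and Remark 4.5, this holds when $\dim Y\le\dim X$.

## References

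[Add] N. Addington, *New derived symmetries of some hyperkähler varieties*, Algebr. Geom. 3 (2016).

[AL] R. Anno, T. Logvinenko, *Spherical DG-functors*, J. Eur. Math. Soc. 19 (2017).

[BGW] C. Brav, Y. Gao, Z. Wang, *Calabi–Yau dimension and Hochschild traces*, arXiv:2612.28036.

[BLS] D. Bergh, V. Lunts, O. Schnürer, *Geometricity for derived categories of algebraic stacks*, Selecta Math. 22 (2016).

[BMMS] M. Bernardara, E. Macrì, S. Mehrotra, P. Stellari, *A categorical invariant for cubic threefolds*, Adv. Math. 229 (2012).

[BO] A. Bondal, D. Orlov, *Reconstruction of a variety from the derived category and groups of autoequivalences*, Compositio Math. 125 (2001).

[BS] D. Bergh, O. Schnürer, *Conservative descent for semi-orthogonal decompositions*, arXiv:1712.06845.

[Cha] D. Chan, *Noncommutative cyclic covers and maximal orders on surfaces*, Adv. Math. 198 (2005).

[Chr] M. Christ, *Spherical monadic adjunctions of stable infinity categories*, arXiv:2010.05294.

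[CI] D. Chan, C. Ingalls, *Conic bundles and Clifford algebras*, arXiv:1101.1705.

[Coh] P. M. Cohn, *Quadratic extensions of skew fields*, Proc. London Math. Soc. 11 (1961).

[HM] A. Hochenegger, C. Meachan, *Frobenius and spherical codomains and neighbourhoods*, Doc. Math. 25 (2020).

[Ill] L. Illusie, *Complexe cotangent et déformations I*, Lecture Notes in Math. 239 (1971).

[K1] A. Kuznetsov, *Derived categories of quadric fibrations and intersections of quadrics*, Adv. Math. 218 (2008).

[K2] A. Kuznetsov, *Lefschetz decompositions and categorical resolutions of singularities*, Selecta Math. 13 (2008).

[K3] A. Kuznetsov, *Calabi–Yau and fractional Calabi–Yau categories*, J. Reine Angew. Math. 753 (2019).

[K4] A. Kuznetsov, *Spinor modifications of conic bundles and derived categories of 1-nodal Fano threefolds*, arXiv:2502.02082.

[KN] B. Keller, P. Nicolás, *Weight structures and simple dg modules for positive dg algebras*, Int. Math. Res. Not. (2013).

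[Lur] J. Lurie, *Higher Algebra* (2017).

[Seg] E. Segal, *All autoequivalences are spherical twists*, Int. Math. Res. Not. (2018).

[Sei] P. Seidel, *Fukaya $A_\infty$-structures associated to Lefschetz fibrations. II*, arXiv:1404.1352.
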